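\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\polylog}{\operatorname{polylog}}

\begin{document}
\title{High-Order Tensor Methods Remain Optimal Outside the Black Box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Accelerated gradient and tensor methods are called optimal because of oracle lower bounds. Those bounds do not apply to an algorithm that can read the program computing the objective. We show that, under standard complexity hypotheses, reading the program does not improve the worst-case exponents. Let $f$ be convex with a Lipschitz $d$-th derivative, and let its derivatives be evaluated by a given Monte Carlo circuit with $s$ gates. Tensor methods find an $\eps$-solution with $O(\eps^{-2/(3d+1)})$ evaluations. We prove that, under the Strong Exponential Time Hypothesis, no algorithm of any kind finds one in time $s\,\eps^{-2/(3d+1)+\delta}$ for a fixed $\delta>0$. This includes the subgradient method ($d=0$) and Nesterov's method ($d=1$). The same holds for the rate $\eps^{-(d+1)/d}$ of nonconvex optimization. For parallel algorithms we obtain an equivalence: any one of these exponents can be lowered if and only if every problem in $\mathsf P$ has polynomial-size circuits whose depth is an arbitrarily small power of the input length. Finally, under the quasi-polynomial form of that hypothesis, the parallel lower bound holds for regression problems given by an explicit matrix. For $d=1$ the problem is nonnegative least squares.

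\medskip
\noindent{\bf Keywords:} convex optimization; tensor method; acceleration; lower bounds; fine-grained complexity.

\medskip
\noindent{\bf Mathematics Subject Classification:} 90C60, 90C25, 68Q17
\end{abstract}

\section{Introduction}

Our subject is the convex problem
\begin{equation}\label{main}
\min_{x\in\R^n}F(x):=f(x)+h(x),
\end{equation}
in which $\nabla^d f$ is Lipschitz continuous and $h$ is a simple convex function.

When $f$ is accessible only through an oracle, the dimension-free complexity of \eqref{main} is known. The cases $d=0$ and $d=1$ are classical \cite{NY,Nes83}, and Monteiro and Svaiter \cite{MS} treated $d=2$. For general $d$, Jiang, Wang and Zhang \cite{JWZ}, and independently two other groups (see \cite{G19}), reached accuracy $\eps$ in $O(\eps^{-2/(3d+1)})$ iterations with a logarithmic line search. The logarithm was later removed \cite{KG,CHJJS}. The matching lower bound is due to Arjevani, Shamir and Shiff \cite{ASS}; see also \cite{Nes21}. Up to logarithms it extends to randomized and quantum algorithms \cite{GKNS}. For stationary points of nonconvex functions the corresponding bound is $\Theta(\eps^{-(d+1)/d})$ \cite{BGMST,CDHS}.

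Each of these lower bounds works by hiding $f$. The hard function is an elementary one composed with a secret rotation, and anyone who sees the rotation can write down a solution. Real objectives, however, arrive as programs, formulas or matrices. Interior-point methods and smoothing \cite{Nes05} beat the oracle bounds precisely by using such descriptions; see the survey \cite{Survey}. The claim of optimality therefore leaves a basic question open:
\begin{quote}
{\bf Does the tradeoff between $d$ and the complexity survive when the algorithm is given a complete description of the objective?}
\end{quote}
Existing hardness results for explicit problems do not determine these exponents. Linear programming is $\mathsf P$-complete \cite{DLR,KRR}, which is evidence against polylogarithmic parallel time. Finding stationary points to exponentially small accuracy is complete for $\mathsf{PPAD}\cap\mathsf{PLS}$ \cite{FGHS}. To our knowledge, no lower bound matching the rates above was known outside oracle models, even for $d=1$.

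We answer the question affirmatively in three settings.
\begin{itemize}
\item {\em Running time} (Theorem~\ref{time}). Under a hypothesis weaker than the Strong Exponential Time Hypothesis (SETH), the optimal running time is the oracle complexity multiplied by the cost of one evaluation, up to arbitrarily small powers.
\item {\em Parallel time} (Theorem~\ref{depth}). The oracle exponents are lower bounds on the depth of polynomial-work algorithms if and only if some problem in $\mathsf P$ needs polynomial depth.
\item {\em Explicit matrices} (Theorem~\ref{explicit}). The convex depth bounds for $d\ge1$ persist for nonnegative regression, under the corresponding hypothesis for quasi-polynomial work.
\end{itemize}
The reductions are unconditional, but the resulting lower bounds are conditional. For depth, the equivalence shows that this cannot be avoided. For time, a solution of our instances can be verified with one evaluation. An unconditional bound would thus separate finding from verifying by a polynomial factor, which is beyond present techniques.

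The first two results come from one lifting theorem. We replace the secret rotation by codewords that record the stages of a long computation. If a point correlates with a codeword, then the evaluator can recover that stage from the point itself. Hence each evaluation performs just one new stage, while every solution reveals all of them.

Several ingredients are borrowed. The chain functions are variants of those in \cite{NY,WS,CDHS}. Embedding a verifiable computation in a continuous problem is a familiar idea for nonconvex problems and equilibria \cite{BPR,HY,CHKPRR}, where Rubinstein \cite{Rub} also used error-correcting codes. Our decoder is Sudan's \cite{Sud}, and our certificates for counting are those of Williams \cite{Wil} and of Bj\"orklund and Kaski \cite{BK}. The third result uses the sum-check technique \cite{LFKN,GKR} in the manner of refereed games \cite{FK} and of \cite{KRR}. The new point there is that the reduction loses only polylogarithmic factors in the Euclidean parameters. Condon \cite{Con} initiated the study of exact limits on parallel speedup.

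Section~\ref{pre} sets up the model. Section~\ref{code} contains the lifting theorem and its two consequences, and Section~\ref{reg} treats explicit matrices. Two technical lemmas are proved in the appendix.

\section{Preliminaries}\label{pre}

\subsection{Notations}

Vectors carry the Euclidean norm, and matrices and tensors the induced operator norm. We write $a_+=\max\{a,0\}$, and $[\,\cdot\,]$ for the indicator of a statement. Constants may depend on $d$. For $d\ge1$ and nonnegative vectors $a^0,\dots,a^d$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{prod}
\sum_t a^0_t a^1_t\cdots a^d_t\le\|a^0\|\,\|a^1\|\cdots\|a^d\|.
\end{equation}

Circuits are Boolean with bounded fan-in. A circuit is {\em shallow} if it has polynomial size and polylogarithmic depth and can be built in polynomial time. Rational arithmetic, sorting and arithmetic of truncated power series have shallow circuits. So does finding a nonzero kernel vector of a matrix over a finite field \cite{BGH,Mul}. An iterative method whose steps are shallow, for example matrix products and linear solves at polynomial precision, has depth equal to its iteration count up to polylogarithmic factors. Lower bounds on depth therefore limit the iteration count of every such method.

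\subsection{The White-Box Model and Chain Functions}

We scale the Lipschitz constant and the initial distance (or gap) to one. Throughout, $1/\eps$ is a sufficiently large integer.

\begin{center}\fbox{\begin{minipage}{5.7in}
{\bf $d$-th Order White-Box Model}
\begin{itemize}
\item $\nabla^df$ is $1$-Lipschitz (with $\nabla^0f=f$), and $\|\nabla^jf(0)\|\le1$ for $1\le j\le d$.
\item A point $x\in\R^n$ is {\em admissible} if $\|x\|\le\eps^{-2}$ and its coordinates have $n/\eps$ binary digits after the point.
\item The algorithm receives $\eps$ and an {\em implementation} of $f$. This is a circuit, of size $s$ and depth $\tau$, that maps each admissible $x$ to $f(x),\dots,\nabla^df(x)$, to $n/\eps$ digits. For $d=0$ it also returns a subgradient. A {\em randomized} implementation uses random bits and errs at each point with probability at most $1/s$.
\item In the {\em convex problem} ($d\ge0$), $f$ is convex and has a minimizer in the unit ball. A solution is an admissible $x$ with $f(x)\le\min f+\eps$. We put $\alpha=2/(3d+1)$.
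\item In the {\em stationarity problem} ($d\ge1$), $f(0)-\inf f\le1$. A solution is an admissible $x$ with $\|\nabla f(x)\|\le\eps$. We put $\alpha=(d+1)/d$.
\end{itemize}
\end{minipage}}\end{center}

Solutions exist and can be found in time $\poly(s/\eps)$. Indeed, on the admissible ball $f$ is $\poly(1/\eps)$-Lipschitz, and so is $\nabla f$ when $d\ge1$. Thus the projected subgradient method solves the first problem. Gradient descent solves the second, along a path of length $O(1/\eps)$.

From now on, fix one of the two problems and its order $d$.

\begin{definition}
A {\em chain} of length $T$ is a sequence of functions $\varphi_1,\dots,\varphi_T=\varphi$ on $\R^T$ such that $\varphi_k$ depends only on $u_1,\dots,u_k$, and $\varphi=\varphi_k$ near every $u$ with $|u_t|<1/2$ for all $t\ge k$.
\end{definition}

\begin{lemma}\label{chain}
For every large $T$ there are a chain of length $T$, an integer $D=O(T^{3/2})$, a rational $\omega>0$ and an accuracy $\eps=\Theta(T^{-1/\alpha})$ with the following property. For every $V\in\R^{n\times T}$ with orthonormal columns, the function
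\begin{equation}\label{hard}
f(x)=\omega\,\varphi(u),\qquad u=DV^\top x,
\end{equation}
meets the requirements of the model, and every solution has $|u_T|\ge1/2$. The values and derivatives of the $\varphi_k$ (subgradients if $d=0$) are computed by shallow circuits.
\end{lemma}

The columns of $V$ will be taken from the following code. It matters that the list size does not depend on the message length.

\begin{lemma}\label{decode}
For integers $\Lambda\ge2$ and $\ell\ge1$ there are unit vectors $v(w)\in\R^{n_0}$, indexed by $w\in\{0,1\}^\ell$, with $n_0=\poly(\Lambda\ell)$, and two shallow circuits. The first computes $v(w)$. The second maps a rational $y$ with $\|y\|\le1$ to a list of at most $2\Lambda^4$ strings that contains every $w$ with $|\langle v(w),y\rangle|\ge2/\Lambda$.
\end{lemma}

\section{Lower Bounds for Objectives Given by Programs}\label{code}

\subsection{The evaluation algorithm and the main theorems}

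\begin{definition}
A {\em certified sequence} consists of strings $w_1,\dots,w_T\in\{0,1\}^\ell$ and two circuits. Given $k$ and $(w_1,\dots,w_{k-1})$, the circuit {\sc Next} returns $w_k$. Given $k$ and any $k$ strings, the circuit {\sc Check} accepts if they are $w_1,\dots,w_k$, and otherwise accepts with probability at most $\beta$. We denote the sizes of the two circuits by $s_N,s_C$ and their depths by $\tau_N,\tau_C$.
\end{definition}

Given such a sequence, take $D,\omega,\eps$ from Lemma~\ref{chain}. Apply Lemma~\ref{decode} with message length $T\ell$ and $\Lambda=4D\eps^{-2}$. Split $x\in\R^n$, $n=Tn_0$, into blocks $x_1,\dots,x_T$, and put
\[
v_t=v(w_1w_2\cdots w_t0\cdots0),\qquad u_t=D\langle v_t,x_t\rangle .
\]
The vectors $v_t$ lie in different blocks, so they form a matrix $V$ with orthonormal columns. Define $f$ by \eqref{hard}. Although $f$ depends on the entire sequence, it can be evaluated with one call of {\sc Next}.

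\begin{algorithm}[H]
\caption{Evaluation of $f$ and its derivatives at an admissible $x$}\label{eval}
\begin{algorithmic}
\STATE {\bf STEP 1.} For each $t$, apply the decoder of Lemma~\ref{decode} to $\eps^2x_t$, obtaining a list $\mathcal L_t$.
\STATE {\bf STEP 2.} For each $t$ and each member of $\mathcal L_t$, run {\sc Check} on its first $t$ strings. Let $k-1$ be the largest $t$ for which a member is accepted ($k=1$ if there is none). Read $w_1,\dots,w_{k-1}$ from that member.
\STATE {\bf STEP 3.} If $k\le T$, obtain $w_k$ from {\sc Next}. Otherwise set $k=T$.
\STATE {\bf STEP 4.} Compute $v_1,\dots,v_k$. Return the value and derivatives of $\omega\varphi_k(u_1,\dots,u_k)$ with respect to $x$.
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Lifting]\label{lift}
There is an integer $c$, depending only on $d$, for which the following holds. The instance above has $\eps=\Theta(T^{-1/\alpha})$ and $n\le(T\ell)^c$. Algorithm~\ref{eval} implements it with error probability at most $T^c\beta$, with
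\[
s\le s_N+T^cs_C+(T\ell)^c,\qquad \tau\le\tau_N+\tau_C+\polylog(T\ell).
\]
From any solution, STEPS 1 and 2 recover $w_1,\dots,w_T$ with the same error probability.
\end{theorem}

\begin{proof}
There are at most $2\Lambda^4T\le T^c$ calls of {\sc Check}, and they run in parallel. Apart from these and the single call of {\sc Next}, all operations are shallow. This gives the bounds on $n$, $s$ and $\tau$.

With probability at least $1-T^c\beta$ no false prefix is accepted; assume this is so. If $|u_t|\ge1/2$, then
\[
|\langle v_t,\eps^2x_t\rangle|\ge\frac{\eps^2}{2D}=\frac2\Lambda,\qquad\|\eps^2x_t\|\le1.
\]
Hence $\mathcal L_t$ contains the true prefix, and {\sc Check} accepts it. If STEP 2 ends with $k\le T$, it follows that $|u_t|<1/2$ for all $t\ge k$. The chain property then gives $f=\omega\varphi_k$ near $x$, so the output is correct. If STEP 2 ends with $k=T+1$, the whole sequence is known and the output is again correct. By Lemma~\ref{chain} every solution has $|u_T|\ge1/2$, so it falls under the latter case.
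\end{proof}

Our first consequence rests on the following statement.

\medskip
\noindent{\bf Counting Hypothesis.} {\em For every $\delta>0$ there is $a$ such that no randomized algorithm counts the satisfying assignments of Boolean formulas with $m$ variables and size $m^a$ in time $O(2^{(1-\delta)m})$.}
\medskip

SETH \cite{IP} for randomized algorithms implies this hypothesis, since $k$-CNF formulas have polynomial size and counting is at least as hard as deciding.

\begin{theorem}[Running time]\label{time}
Assume the Counting Hypothesis, and fix $\delta>0$ and $C$. No randomized algorithm, given a randomized implementation of size $s$, finds a solution with probability $2/3$ in time
\begin{equation}\label{toofast}
s^{1+o(1)}\,\eps^{-\alpha+\delta}+(n/\eps)^C .
\end{equation}
\end{theorem}

The optimal oracle methods spend $O(s\,\eps^{-\alpha})$ time on evaluations. The last term of \eqref{toofast} allows for any polynomial amount of further work, such as solving tensor subproblems.

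\begin{theorem}[Parallel time]\label{depth}
The following are equivalent.
\begin{itemize}
\item[\rm(a)] There is $\delta>0$ such that, for every $\eta>0$, randomized circuits of size $\poly(s/\eps)$ and depth $O(\tau\,\eps^{-\alpha+\delta}s^\eta)$ find a solution with probability $2/3$ from the description of any deterministic implementation of size $s$ and depth $\tau$.
\item[\rm(b)] For every $\eta>0$, every problem in $\mathsf P$ has polynomial-size circuits of depth $O(m^\eta)$ on inputs of length $m$.
\end{itemize}
\end{theorem}

Statement (b) involves neither $d$ nor convexity. So if one of the exponents can be lowered in the sense of (a), then all of them can.

\subsection{Proof of Theorem~\ref{time}}

Suppose that an algorithm with running time \eqref{toofast} exists, where we may assume $\delta<\alpha$. Let $\Gamma$ be a formula with $m$ variables and size $g=\poly(m)$. For a small constant $\theta\in(0,1/4]$ chosen below, put
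\[
T=2^{\lfloor\theta m\rfloor},\qquad K=T^{c+1},
\]
with $c$ from Theorem~\ref{lift}. Split the variables into groups $(t,y,z)$ that range over $T$, $K$ and $2^m/(TK)$ Boolean assignments respectively. Identify the assignments of the first group with $1,\dots,T$.

Choose a prime $p\in(2^{3m},2^{3m+1})$ by random sampling. Replace negation by $1-a$, conjunction by $ab$ and disjunction by $a+b-ab$. This turns $\Gamma$ into a polynomial $\hat\Gamma$ over $\F_p$, of degree at most $g$, that agrees with $\Gamma$ on Boolean inputs. Let $\psi$ be the polynomial curve of degree less than $K$ for which $\psi(0),\dots,\psi(K-1)$ are all the Boolean assignments of $y$. Define
\[
Q_t(X)=\sum_{z}\hat\Gamma(t,\psi(X),z),\qquad
w_t=\big(Q_t(0),\dots,Q_t(gK-1)\big).
\]
Then $\deg Q_t<gK$, the strings $w_t$ have length $\ell=K\poly(m)$, and
\begin{equation}\label{count}
\#\Gamma=\sum_{t=1}^T\sum_{j=0}^{K-1}Q_t(j)\bmod p .
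\end{equation}

One value of $Q_t$ costs $(2^m/(TK)+K^2)\poly(m)$ gates. The circuit {\sc Next} computes $gK$ such values, so
\[
s_N\le(2^m/T+K^3)\poly(m).
\]
The circuit {\sc Check} first rejects any string that is not a list of residues. It then draws $\xi$ uniformly from $\{0,\dots,2^{3m}-1\}$, interpolates each submitted string at $\xi$, and compares the result with $Q_t(\xi)$. Distinct polynomials of degree less than $gK$ agree at fewer than $gK$ points. Therefore
\[
\beta\le gK\,2^{-3m},\qquad s_C\le(2^m/K+TK^2)\poly(m).
\]
Since $K=T^{c+1}$, Theorem~\ref{lift} yields an implementation with
\[
s\le\big(2^m/T+T^{O(1)}\big)\poly(m),\qquad (n/\eps)^C\le T^{O(1)}\poly(m).
\]
The exponents of $T$ here depend only on $d$ and $C$. Fix $\theta$ so that these powers of $T$ are at most $2^{m/2}$. Then $s\le2^{(1-\theta+o(1))m}$, and the error probability is at most $T^c\beta\le2^{-m}\le1/s$ for large $m$. The circuit consists of repeated copies of explicit polynomial-size pieces, and can be written down in time $2^{(1-\theta+o(1))m}$.

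Run the assumed algorithm on this circuit. Since $\eps^{-\alpha}=O(T)$, it takes time
\[
2^{(1-\theta+o(1))m}\,T^{1-\delta/\alpha}+2^{m/2}\poly(m)=2^{(1-\theta\delta/\alpha+o(1))m}.
\]
Recover $w_1,\dots,w_T$ from its output by Theorem~\ref{lift}, and evaluate \eqref{count}. A constant number of repetitions makes the error probability small. The saving $\theta\delta/\alpha$ does not depend on the degree of the polynomial $g$, so the Counting Hypothesis fails. \qed

\subsection{Proof of Theorem~\ref{depth}}

Assume (a), with $\delta<\alpha$. Consider a circuit of size $S$ and depth at most $T\le S$, together with an input $\xi$. Let $w_t$ list the values of the gates at depth $t$, padded to $\ell=S$ bits. Each $w_t$ is obtained from $\xi$ and the earlier strings by one layer of gates. A prefix is correct exactly when each of its gates is consistent with its inputs. So {\sc Next} and {\sc Check} are deterministic and shallow, and $\xi$ enters them only as a list of constants.

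Theorem~\ref{lift} gives an implementation with $s=\poly(S)$, $\tau=\polylog S$ and $\eps^{-\alpha}=O(T)$. Every bit of its description is either fixed or a bit of $\xi$. Feed this description to the circuit from (a), and then recover $w_1,\dots,w_T$. The original circuit is thereby evaluated in size $\poly(S)$ and depth
\begin{equation}\label{speed}
O\big(T^{1-\delta/\alpha}S^{\eta}\big),
\end{equation}
for any prescribed $\eta>0$. To remove the randomness, take the majority of $O(S)$ parallel trials and fix a choice of random bits that works for every $\xi$.

Now fix a problem in $\mathsf P$. Let $\gamma_*<\infty$ be the infimum of those $\gamma>0$ for which it has polynomial-size circuits of depth $O(m^\gamma)$. For any such $\gamma$, \eqref{speed} with arbitrarily small $\eta$ shows that $\gamma_*\le(1-\delta/\alpha)\gamma$. Hence $\gamma_*=0$, which is (b).

Conversely, a solution can be computed in time $\poly(s/\eps)$. With $1/\eps$ written in unary, each of its bits is a problem in $\mathsf P$. Under (b) it therefore has polynomial-size circuits of depth $O((s/\eps)^{\eta})$ for every $\eta>0$. This gives (a) with $\delta=\alpha/2$. \qed

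\subsection{Comparison with the Oracle Lower Bounds}

An oracle lower bound draws $V$ at random and argues that a query is unlikely to correlate with a column not yet seen. Here $V$ is determined by the input, and a query may correlate with any column. What replaces secrecy is that such a query supplies the information needed to reconstruct that column.

In the nonconvex embeddings of \cite{HY,Rub}, the function is defined locally around a path, and a point must be decoded only when it lies close to that path. The convex function \eqref{hard} instead depends on all $T$ directions at once, already at correlations of order $T^{-3/2}$. This is why list decoding is needed. Theorem~\ref{lift} uses nothing about $\varphi$ beyond Lemma~\ref{chain}, so it applies to any other lower bound built on such a chain.

\section{An Explicit Regression Problem and Its Parallel Complexity}\label{reg}

The objectives of Section~\ref{code} are given by elaborate programs. We now show that the parallel obstruction is present in an elementary instance of \eqref{main}. For $d\ge1$, let a rational matrix $A$ and vector $b$ be divided into row blocks $A_\nu,b_\nu$, and consider
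\begin{equation}\label{nnr}
\min_{x\ge0}\ f(x)=\sum_\nu\|A_\nu x-b_\nu\|^{d+1}.
\end{equation}
We promise that $\|A\|\le1$ and that $Ax=b$ has a solution $x\ge0$ with $\|x\|\le1$. The task is to find $x\ge0$ with $f(x)\le\eps$.

The $(d+1)$-st derivative of $\|\cdot\|^{d+1}$ is homogeneous of degree zero, hence bounded away from the origin. By \eqref{prod}, $\nabla^df$ is therefore $O(1)$-Lipschitz. So the composite method of \cite{JWZ} needs $O(\eps^{-2/(3d+1)})$ iterations.

\begin{theorem}\label{explicit}
Suppose that, for some $d\ge1$ and $\delta>0$, instances of \eqref{nnr} of length $N$ are solved by randomized circuits of size $2^{\polylog(N/\eps)}$ and depth
\[
\eps^{-2/(3d+1)+\delta}\polylog(N/\eps).
\]
Then, for every $\eta>0$, every problem in $\mathsf P$ has circuits of size $2^{\polylog m}$ and depth $O(m^\eta)$.
\end{theorem}

For $d=1$ the accelerated projected gradient method has depth $\eps^{-1/2}\polylog(N/\eps)$. Its exponent is thus optimal for nonnegative least squares under this hypothesis, whatever linear algebra a competing method uses. For $d\ge2$ we claim only the lower bound, since we do not know that the constrained tensor subproblems have shallow circuits.

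\subsection{The Construction}

At the cost of a constant factor in depth and a polynomial factor in size, any circuit can be arranged in $T=2^L$ layers of $S=2^\mu\ge T$ NAND gates, with every gate of the last layer equal to the output. Here $L\ge1$. Let $z^j\in\{0,1\}^S$ be the values in layer $j$, with $z^0$ the input.

Let $\F$ be a field whose size $q$ is the least power of $4$ with $q\ge12\mu L$. Let $\hat z^j:\F^\mu\to\F$ be the multilinear extension of $z^j$. Let $\Pi_j(r,y,y')$ be the multilinear extension of the predicate ``gate $r$ of layer $j$ reads gates $y$ and $y'$''. For $0\le k\le2\mu$, define $p^j_k(r,y_1,\dots,y_k)$ by summing
\[
\Pi_j(r,y,y')\big(1-\hat z^{j-1}(y)\hat z^{j-1}(y')\big),\qquad (y,y')=(y_1,\dots,y_{2\mu}),
\]
over Boolean $y_{k+1},\dots,y_{2\mu}$. Then $p_0^j=\hat z^j$, and $p^j_k$ has degree at most two in $y_k$.

Bisect $[0,T]$ repeatedly to obtain a binary tree of intervals $\nu=[i,j]$, whose leaves have length one. A {\em context} $C$ of $\nu$ contains one pair $(r,\beta)\in\F^\mu\times\F$ for each proper ancestor $[i',j']$ of $\nu$. This pair is read as the claim $\hat z^{i'}(r)=\beta$. We write $[C]=1$ if all the claims are true, and $[C]=0$ otherwise. For $r,r'\in\F^\mu$ put $r^k=(r'_1,\dots,r'_k,r_{k+1},\dots,r_\mu)$.

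For each node $\nu=[i,j]$ and each context $C$ of $\nu$ we introduce the following nonnegative variables, listed with their {\em intended values}:
\begin{align*}
e^t_C(r,\sigma)&:\ [C]\,[\hat z^t(r)\ne\sigma], &&t\in\{i,j\};\\
U_{C,k}(r,r',\beta,\sigma)&:\ [C]\,[\hat z^i(r)=\beta]\,[\hat z^i(r^k)\ne\sigma], &&\nu\text{ internal},\ 0\le k\le\mu;\\
W_{C,k}(r,r',\sigma,\sigma')&:\ [C]\,[\hat z^i(r^{k-1})=\sigma]\,[\hat z^i(r^k)\ne\sigma'], &&\nu\text{ internal},\ 1\le k\le\mu;\\
G_{C,k}(r,y_{\le k},\sigma)&:\ [C]\,[p^j_k(r,y_{\le k})\ne\sigma], &&\nu\text{ a leaf},\ 0\le k\le2\mu.
\end{align*}
Two siblings have the same contexts, and they share the variables $e$ at their common endpoint. At a leaf, $G_{C,0}$ is identified with $e_C^j$.

The constraints below are imposed for all values of the free indices. Expectations are over the indicated uniform element of $\F$. At an internal node, let $C'$ denote $C$ extended by $(r,\beta)$, which is a context of both children. We require
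\begin{align}
e^j_C(r',\sigma)&\le e^i_C(r,\beta)+e^j_{C'}(r',\sigma),\label{r1}\\
e^i_{C'}(r',\sigma)&\le U_{C,\mu}(r,r',\beta,\sigma),\qquad U_{C,0}(r,r',\beta,\beta)\le0,\label{r2}\\
U_{C,k}(r,r',\beta,\sigma')&\le U_{C,k-1}(r,r',\beta,\sigma)+W_{C,k}(r,r',\sigma,\sigma'),\label{r3}\\
\E_{r_k}W_{C,k}\big(r,r',P(r_k),P(r'_k)\big)&\le\tfrac1{q-1}\,\E_{r_k}e^i_C\big(r^{k-1},P(r_k)\big),\label{r4}
\end{align}
where $P$ ranges over the polynomials of degree at most one. At a leaf we require
\begin{align}
G_{C,k-1}\big(r,y_{<k},P(0)+P(1)\big)&\le\tfrac q{q-2}\,\E_{y_k}G_{C,k}\big(r,y_{\le k},P(y_k)\big),\label{r5}\\
G_{C,2\mu}\big(r,y,y',\Pi_j(r,y,y')(1-\sigma\sigma')\big)&\le e^i_C(y,\sigma)+e^i_C(y',\sigma'),\label{r6}
\end{align}
where $P$ ranges over the polynomials of degree at most two. At the root, whose context is empty, we add
\begin{equation}\label{r7}
e^0(r,\hat z^0(r))\le0,\qquad e^T(r,0)\ge1 .
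\end{equation}
Adding a nonnegative slack variable to each inequality gives a system $Ax=b$, $x\ge0$, with one row block for each node. It has size $2^{O(L\mu\log q)}=2^{\polylog S}$. It can be written down in depth $\polylog S$, because it involves only the wiring and the input.

It remains to choose the norms. We call the indices $r,r',y,y'$ {\em seeds}, and the indices $\beta,\sigma,\sigma',P$ {\em values}. The same terms apply to the entries of $C$. A {\em family} of variables or of constraints is obtained by fixing the node, the type and $k$ (or $t$), and letting the seeds and values vary. Each node has $O(\mu)$ families. For vectors of variables and for vectors of residuals we use
\begin{equation}\label{norm}
\|x\|^2=\sum_{\text{families}}\ \E_{\text{seeds}}\sum_{\text{values}}x^2,
\end{equation}
with uniformly distributed seeds. As $q$ is a power of $4$, scaling rows and columns by powers of two turns \eqref{norm} into the usual Euclidean norm.

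\subsection{The Complexity Analysis}

\begin{proposition}\label{gap}
We have $\|A\|^2=O(\mu q^3)$. If the circuit outputs $1$, the system has a solution $x\ge0$ with $\|x\|^2=O(T\mu q^3)$. If it outputs $0$, then every $x\ge0$ satisfies
\[
\sum_\nu\|A_\nu x-b_\nu\|\ge\frac1{305\mu}.
\]
\end{proposition}

\begin{proof}
{\em The norm of $A$.} Consider one term in one family of constraints, and treat an expectation as a single term. If the seeds of the constraint and the averaged coordinate are uniform, then so are the seeds of the variable that this term reads. For fixed seeds, at most $q^3$ values of the constraint lead to the same variable, since the values in $C$ are unchanged. By Jensen's inequality the term is an operator of squared norm $O(q^3)$. Each family of constraints has $O(1)$ terms, and each family of variables occurs in $O(\mu)$ terms. Hence $\|A\|^2=O(\mu q^3)$.

{\em Output $1$.} We check the intended values. Constraints \eqref{r1}--\eqref{r3} and \eqref{r6} follow directly from the definitions. So does \eqref{r7}, because $\hat z^T\equiv1$. For the other two, assume $[C]=1$, as otherwise both sides vanish.

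In \eqref{r4}, the map $r_k\mapsto\hat z^i(r^{k-1})$ is affine, and its value at $r'_k$ is $\hat z^i(r^k)$. If this map equals $P$, both sides vanish. If not, it agrees with $P$ at no more than one point, so the left side is at most $1/q$ and the right side is at least $1/q$.

In \eqref{r5}, if the left side is $1$, then $P$ differs from $y_k\mapsto p^j_k(r,y_{\le k})$. The two polynomials then disagree at $q-2$ or more points, and the right side is at least $1$.

All variables and slacks are $O(1)$, and they vanish unless $[C]=1$. For fixed seeds, each family thus has at most $q^3$ nonzero entries. There are $O(T\mu)$ families, which gives the bound on $\|x\|^2$.

{\em Output $0$.} Fix $x\ge0$ and put $V_\nu=\|A_\nu x-b_\nu\|$. For each choice of seeds, give the value indices their true values, namely the appropriate evaluations or restrictions of $\hat z^t$ and $p^j_k$. Do the same inside $C$. Then average over the seeds. By the Cauchy--Schwarz inequality, each family of constraints at $\nu$ holds for these averages up to an additive error $V_\nu$.

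Denote the average of $e^t$ at $\nu$ by $E_\nu^t$. Let $\Sigma_\nu$ be the sum of $V_{\nu'}$ over $\nu$ and its descendants. We show by induction on the height that
\begin{equation}\label{ind}
E^j_\nu\le\gamma_\nu E^i_\nu+K_\nu\,\mu\,\Sigma_\nu,
\end{equation}
where $\gamma_\nu=3$ and $K_\nu=37$ at a leaf, while $\gamma_\nu=1+1/L$ and $K_\nu=\gamma_{\nu'}K_{\nu'}$ at a node with a child $\nu'$.

At a leaf, combine the $2\mu$ families \eqref{r5} with \eqref{r6}. Since $(q/(q-2))^{2\mu}\le e^{0.4}<3/2$, we obtain
\[
E^j_\nu\le\tfrac32\big(2E_\nu^i+(2\mu+1)V_\nu\big),
\]
which implies \eqref{ind}.

Now let $\nu$ be internal, with children $\nu'$ and $\nu''$ in this order. By \eqref{r1},
\[
E_\nu^j\le E_\nu^i+E^j_{\nu''}+V_\nu .
\]
By \eqref{r2}--\eqref{r4} and the choice of $q$,
\[
E^i_{\nu'}\le\frac{\mu}{q-1}E^i_\nu+(2\mu+2)V_\nu\le\frac1{9L}E_\nu^i+4\mu V_\nu .
\]
The children share their variables at the midpoint, and $\gamma_{\nu'}=\gamma_{\nu''}\le3$. Two applications of the induction hypothesis therefore give
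\[
E^j_{\nu''}\le9E^i_{\nu'}+\gamma_{\nu'}K_{\nu'}\,\mu\,(\Sigma_{\nu'}+\Sigma_{\nu''}).
\]
Together these three inequalities yield
\[
E^j_\nu\le(1+1/L)E^i_\nu+37\mu V_\nu+K_\nu\,\mu\,(\Sigma_{\nu'}+\Sigma_{\nu''}),
\]
which proves \eqref{ind}.

At the root, $K_\nu\le111(1+1/L)^L<302$ and $\gamma_\nu\le2$. Because $\hat z^T\equiv0$, constraint \eqref{r7} gives $E^0_\nu\le V_\nu$ and $1\le E^T_\nu+V_\nu$. Hence $1\le305\mu\Sigma_\nu$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{explicit}.} We have $\mu,q=\polylog S$. Rescale $A$, $b$ and $x$ by powers of two so that $\|A\|\le1$ and, when the output is $1$, the solution in Proposition~\ref{gap} has norm at most one. The residuals shrink by a factor $T^{1/2}\polylog S$. There are fewer than $2T$ blocks. So when the output is $0$, H\"older's inequality gives, for every $x\ge0$,
\[
f(x)\ge(2T)^{-d}\Big(\sum_\nu\|A_\nu x-b_\nu\|\Big)^{d+1}\ge\frac{T^{-(3d+1)/2}}{\polylog S}.
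\]
Choose $\eps$ within a constant factor of this bound and at most a third of it. Run the assumed circuit, and accept if it returns $x\ge0$ for which $f(x)$, computed to accuracy $\eps/2$, is at most $2\eps$. If the output is $1$, the promise holds and we accept with probability at least $2/3$. If it is $0$, we never accept.

After fixing the random bits as in the proof of Theorem~\ref{depth}, we have evaluated the given circuit in size $2^{\polylog S}$ and depth $T^{1-\delta'}\polylog S$, for a constant $\delta'>0$. Repeating this transformation a constant number of times keeps the size quasi-polynomial and reduces any polynomial depth to $O(m^\eta)$. \qed

\section{Concluding Remark}

The results carry over to linearly convergent methods. For $d=1$, adding $\eps\|x\|^2/4$ to a convex instance produces a condition number $\kappa=O(1/\eps)$. An $\eps/4$-solution of the new instance solves the old one. Under the respective hypotheses, the factor $\sqrt\kappa$ in the bound $\sqrt\kappa\log(1/\eps)$ therefore cannot be replaced by $\kappa^{1/2-\delta}$ in any of our three settings.

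Theorem~\ref{time} uses randomness inside the implementation, but only to test polynomial identities. Theorem~\ref{lift} gives deterministic implementations whenever {\sc Check} is deterministic. This is the case, for example, if $w_t$ is the unique solution of the $t$-th of $T$ search puzzles. The time bound then follows from the different assumption that such a batch admits no polynomial saving over solving each puzzle by exhaustive search.

Two questions remain open. Our instances have dimension polynomial in $1/\eps$, so they do not show that cutting-plane methods are optimal in the white-box model. We also have no bound on sequential time for an explicit matrix problem such as \eqref{nnr}.

\appendix
\section{Proofs of the lemmas in Section~\ref{pre}}

\noindent{\bf Proof of Lemma~\ref{chain}.} In every case we take $\omega=1/(c_dD^{d+1})$ for a large integer constant $c_d$. We take $\eps$ to be the reciprocal of an integer, strictly below the lower bound obtained and within a constant factor of it.

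For $d\ge1$, $\varphi$ will be a sum of terms that each involve two consecutive coordinates and have an $O(1)$-Lipschitz $d$-th derivative. By \eqref{prod}, $\nabla^d\varphi$ is then $O(1)$-Lipschitz, and so $\nabla^df$ is $1$-Lipschitz. For $d=0$, $\varphi$ will be $1$-Lipschitz. All the functions are sums or maxima of fixed piecewise polynomials with rational coefficients, so shallow circuits evaluate them.

{\em The convex problem.} Put $u_0=2T$, $D=\lceil2T^{3/2}\rceil$ and
\[
\varphi_k(u)=\sum_{t=1}^k(u_{t-1}-u_t-1)_+^{d+1}\quad(d\ge1),\qquad
\varphi_k(u)=\max_{1\le t\le k}(2T-t-u_t)_+\quad(d=0).
\]
Suppose $|u_t|<1/2$ for all $t\ge k$, and let $t>k$. Then $u_{t-1}-u_t-1<0$ and $2T-t-u_t<2T-k-u_k$. These inequalities are strict, so the chain property holds in both cases.

The function $\varphi$ is convex and nonnegative. It vanishes at $(2T,\dots,2T)$, which has norm at most $D$. Near the origin $\varphi=(2T-1-u_1)^{d+1}$, so $D\ge2T$ gives $\|\nabla^jf(0)\|\le1$.

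Now let $|u_T|<1/2$. The $T$ numbers $u_{t-1}-u_t-1$ have sum $T-u_T\ge T/2$. Jensen's inequality gives $\varphi(u)\ge2^{-d-1}T$ for $d\ge1$, and the term $t=T$ gives the same bound for $d=0$. Hence
\[
f(x)-\min f\ge\omega\,2^{-d-1}T=\Theta\big(T^{-(3d+1)/2}\big).
\]

{\em The stationarity problem.} Fix a piecewise polynomial $\Psi\in C^{d+1}$ with rational coefficients such that $\Psi=0$ on $(-\infty,1/2]$, $\Psi=1$ on $[1,\infty)$ and $\Psi'>0$ in between. Put
\[
\Phi(a)=\Psi(3/4+a/8),\qquad\chi(a)=\int_0^{-a}\Psi .
\]
With $u_0=1$ and $D=\lceil T^{1/(d+1)}\rceil$, define
\[
\varphi_k(u)=\sum_{t=1}^k\big(\chi(u_t)-\Psi(u_{t-1})\Phi(u_t)\big).
\]
The $t$-th term vanishes whenever $|u_{t-1}|,|u_t|<1/2$, which gives the chain property. Since $\varphi(0)\le0$ and $\varphi\ge-T$, we have $f(0)-\inf f\le1$. Near the origin $\varphi=-\Phi(u_1)$, so $\|\nabla^jf(0)\|\le1$.

If $|u_T|<1/2$, let $t$ be the first index with $u_t<1$. Then $\Psi(u_{t-1})=1$, and the next term, if present, contributes $-\Psi'(u_t)\Phi(u_{t+1})\le0$ to $\partial_t\varphi$. Therefore
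\[
\partial_t\varphi(u)\le-\Psi(-u_t)-\Phi'(u_t)\le-\min\Big\{1,\ \min_{[-1,1]}\Phi'\Big\}<0 .
\]
It follows that $\|\nabla f(x)\|=\Omega(\omega D)=\Omega(T^{-d/(d+1)})$. \qed

\bigskip
\noindent{\bf Proof of Lemma~\ref{decode}.} Let $M$ be the least power of $4$ with $M\ge4\Lambda^6\ell$, and let $p\in(M,2M)$ be prime. View $w$ as the coefficient vector of a polynomial $P_w\in\F_p[X]$ of degree less than $\ell$. Index the coordinates by $(a,\sigma)\in\{0,\dots,M-1\}\times\F_p$. Let $v(w)$ equal $M^{-1/2}$ at the $M$ points $(a,P_w(a))$, and zero elsewhere.

Given $y$, put $Z=\{(a,\sigma):|y_{a,\sigma}|\ge1/(\Lambda\sqrt M)\}$. Then $|Z|\le\Lambda^2M$. Suppose $|\langle v(w),y\rangle|\ge2/\Lambda$. The coordinates outside $Z$ contribute at most $1/\Lambda$ to this inner product. If the graph of $P_w$ meets $Z$ in $k$ points, these contribute at most $\sqrt{k/M}$. Hence $k\ge M/\Lambda^2$.

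Following \cite{Sud}, find a nonzero $Q\in\F_p[X,Y]$ that vanishes on $Z$, with $\deg_XQ\le M/(2\Lambda^2)$ and $\deg_YQ\le2\Lambda^4$. This is a homogeneous linear system with more than $\Lambda^2M$ unknowns, so $Q$ exists. The polynomial $Q(X,P_w(X))$ has degree at most $M/(2\Lambda^2)+2\Lambda^4(\ell-1)<M/\Lambda^2$, and it has at least $M/\Lambda^2$ roots. It is therefore zero. At most $\deg_YQ\le2\Lambda^4$ polynomials $P$ satisfy $Q(X,P(X))=0$, and it remains to find them in parallel.

Since $p>\deg_YQ$, Taylor's formula in $Y$ shows that for some $j<\deg_YQ$ the polynomial $H=\partial_Y^jQ$ satisfies
\[
H(X,P_w(X))=0,\qquad\partial_YH(X,P_w(X))\ne0 .
\]
The second polynomial has degree less than $p$, so it is nonzero at some $a\in\F_p$. Run Newton's iteration $Y\leftarrow Y-H/\partial_YH$ in $\F_p[[X-a]]$ from the constant $\sigma=P_w(a)$. Each step doubles the number of correct coefficients, so $\lceil\log_2\ell\rceil$ steps determine $P_w$.

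The decoder runs this iteration for all triples $(j,a,\sigma)$ with $\partial_Y^{j+1}Q(a,\sigma)\ne0$, in parallel. It keeps those results $P$ that have coefficients in $\{0,1\}$ and satisfy $Q(X,P(X))=0$, and it removes duplicates. Every one of these operations is shallow. \qed

\end{document}
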